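\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bS}{\mathbf S}
\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Small sums of dilates come from global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $\Lambda$ be finite subsets of a field, with $2\le|\Lambda|\le|A|$.
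Let $K\ge2$ and assume that $|A+\lambda\cdot A|\le K|A|$ for every
$\lambda\in\Lambda$. Examples are obtained by taking elements of small height in
a number field. We prove a converse.

If $\log|A|\log|\Lambda|\ge C(\log K)^{2+\eps}$, where $C=C(\eps)$, and if some
element of $\Lambda$ lies in no subfield of size at most $|A|^{1+\eps}$, then
$\Lambda$ is a homomorphic image of a set of elements of height at most $K^C$ in
a single global field. The exponent $2$ cannot be lowered. For a bounded number
of dilates, we find the least expansion up to a constant factor in the exponent,
uniformly in the dilates and in the field.
\end{abstract}

\maketitle

\section{Introduction}

Let $A,B$ be finite subsets of a field $E$ and let $\lambda\in E$. We write
$$A+B=\{a+b : a\in A,\ b\in B\}\quad\text{and}\quad
\lambda\cdot A=\{\lambda a: a\in A\}.$$
For fixed coefficients in characteristic zero, the least size of a sum of dilates
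is well understood. Bukh~\cite{Bukh} found the main term for integer
coefficients. Hamidoune and Ru\'e~\cite{HR} conjectured that the error term is
bounded, and proved this for $2\cdot A+k\cdot A$ with $k$ an odd prime. Their
conjecture was settled by Balog and Shakan~\cite{BS} for two summands and by
Shakan~\cite{Shakan} in general. For algebraic coefficients, Krachun and
Petrov~\cite{KP} and Conlon and Lim~\cite{CLalg} showed that the main term is
given by a height. See Yan~\cite{Yan} for sums of linear transformations. For
transcendental $\lambda$, Conlon and Lim~\cite{CLtr} proved that
$|A+\lambda\cdot A|\ge \exp(c\sqrt{\log|A|})|A|$, which matches a construction
of Konyagin and \L aba~\cite{KL}. In positive characteristic, there are bounds
for a fixed integer dilate modulo a large prime~\cite{Plagne,Fiz,CLp} and for
transcendental dilates in function fields~\cite{Bloom}.

The sum-product problem raises a different question. There, a set $A$ satisfies
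\begin{equation}\label{hyp}
|A+\lambda\cdot A|\le K|A|\quad\text{for every }\lambda\in\Lambda,
\end{equation}
where $K\ge 2$ and $\Lambda$ vary with $A$, and nothing is known in advance about
the arithmetic of $\Lambda$. Incidence theorems bound the \emph{size} of
$\Lambda$. For real sets with $K\le c|A|$, the Szemer\'edi--Trotter theorem gives
$|\Lambda|=O(K^2)$, and Lewko~\cite{Lewko} has proved an analogue in prime fields.
We ask for the \emph{structure} of $\Lambda$.

Let $F$ be a number field of degree at most $k$, and let $\Lambda$ consist of
elements of height at most $2^k$ relative to $F$. If $A$ is the set of integers
of $F$ whose conjugates lie in a large disc about $0$, a count of lattice points
gives \eqref{hyp} with $K=4^k+o(1)$. Sets of this kind underlie the sharp
incidence configurations of Guth and Silier~\cite{GS} and Currier~\cite{Currier},
and the disproof of the real sum-product conjecture by Bloom, Sawin, Schildkraut
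and Zhelezov~\cite{BSSZ}.

We show that small height in a global field is the only reason for \eqref{hyp}.
Let $\eps>0$, let $2\le|\Lambda|\le|A|$, and assume that some element of
$\Lambda$ lies in no subfield of size at most $|A|^{1+\eps}$. Our main result
says that if \eqref{hyp} holds and
\begin{equation}\label{range}
\log|A|\,\log|\Lambda|\ge C(\log K)^{2+\eps},
\end{equation}
then the whole of $\Lambda$ lifts to one global field, where its elements have
height at most $K^C$. The constant $C$ depends only on $\eps$. In characteristic
zero, $\Lambda$ itself generates a number field of degree at most $C\log K$. To
illustrate the finite case, let $A\subset\F_p$ be large, with $|A|\le p^{0.99}$,
$K\le\exp((\log|A|)^{0.99})$ and $K^{0.01}\le|\Lambda|\le|A|$. Then $\Lambda$ is
the reduction, modulo a prime ideal, of a set of elements of height $K^{O(1)}$ in
a number field of degree $O(\log K)$.

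The exponent $2$ in \eqref{range} is best possible, whatever the relative sizes
of $A$ and $\Lambda$. Let $B_D$ be the set of values, at a transcendental number,
of the polynomials of degree less than $D$ with integer coefficients in
$[0,2^D)$. Take $A=B_D$ and $\Lambda=B_e$, with $2\le e\le D$. With logarithms to
base $2$, we have \eqref{hyp} with
$$\log K=(D+e)(D+2e)-D^2\le5\sqrt{\log|A|\log|\Lambda|},$$
although $\Lambda$ lies in no number field. We do not know whether $\eps$ can be
removed from \eqref{range}. This would be needed to allow $K$ to be a fixed power
of $|A|$.

Section 2 collects the facts we need on sumsets, heights and prime ideals. In
Section 3, we count the values taken at a point by the integer polynomials of
bounded size. In Section 4, we show that small sums of dilates force this count
to be small. We deduce that the least value of
$$\log\frac{|A+x_1\cdot A+\dots+x_m\cdot A|}{|A|}
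\quad\text{has order}\quad
\inf_{Z}\ v(Z)^{1/\dim Z}(\log|A|)^{1-1/\dim Z},$$
in the sense of Theorem~\ref{few}. Here $Z$ runs over the irreducible arithmetic
varieties of positive dimension through $(x_1,\dots,x_m)$, and $v(Z)$ is a
volume. The constants depend neither on the $x_i$ nor on $E$. The theorem
of~\cite{CLtr} is the case of one transcendental complex number. Section 5
contains the main result, Theorem~\ref{main}, and an application to planar sets
with many small projections.

\section{Preliminaries and terminology}

Logarithms are to base $2$. In Sections 2 to 4, the constants implied by $\ll$
depend only on the number $m$ of variables, and on $\eps$ when it is present.

We use the Pl\"unnecke--Ruzsa inequality in the following form.

\begin{lemma}[\cite{Ruzsa}]\label{PR}
Let $A,B_1,\dots,B_j$ be finite nonempty subsets of an abelian group with
$|A+B_i|\le L_i|A|$ for all $i$. Then $|B_1+\dots+B_j|\le L_1\cdots L_j|A|$.
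\end{lemma}

Put $K_\lambda=|A+\lambda\cdot A|/|A|$. As in \cite{Bukh}, the lemma applied to
$A$ and to $\lambda\cdot A$ gives
\begin{equation}\label{calculus}
K_{\lambda+\mu}\le K_1K_\lambda K_\mu,\qquad K_{\lambda\mu}\le K_\lambda K_\mu,
\qquad K_1\le K_\lambda^2\ \text{ if }\lambda\ne0.
\end{equation}

A \emph{global field} $F$ is a finite extension of $\Q$ or of $\F_p(t)$. With the
usual normalized absolute values, the (logarithmic) \emph{height} of a finite set
$B\subset F$ is
$$h_F(B)=\sum_w\log\max\bigl(1,\max_{b\in B}\|b\|_w\bigr),$$
where $w$ runs over the places of $F$. We write $h_F(y)=h_F(\{y\})$. The height
in the introduction is $2^{h_F}$. The following facts are standard.
\begin{itemize}
\item $h_F(y^j)=jh_F(y)$ for $j\ge1$, $h_F(yz)\le h_F(y)+h_F(z)$, and
$h_F(y\pm z)\le h_F(y)+h_F(z)+h_F(2)$.
\item If $F'$ is a finite extension of $F$, then $h_{F'}=[F':F]h_F$ on $F$.
\item In characteristic zero, $h_F(2)=[F:\Q]$. In characteristic $p$, we have
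$h_F(2)=0$, and $h_F(t)=[F:\F_p(t)]\log p$ for $t$ transcendental.
\item If $y\ne0$ vanishes at a finite place whose residue field has $q$ elements,
then $h_F(y)\ge\log q$. This is Liouville's inequality.
\end{itemize}

\begin{lemma}\label{root}
If $y\in F$ is a root of a nonzero polynomial with coefficients in $B$, then
$h_F(y)\le h_F(B)+h_F(2)$.
\end{lemma}

\begin{proof}
Let $a$ be the leading coefficient. Cauchy's bound gives
$$\max(1,\|y\|_w)\le\max(1,\|2\|_w)\max_{b\in B}\|b\|_w/\|a\|_w.$$
Take the product over $w$ and apply the product formula to $a$.
\end{proof}

Let $\cP_N$ be the set of polynomials in $\Z[T_1,\dots,T_m]$ of total degree at
most $N$ for which the absolute values of the coefficients add up to at most
$2^N$. Then $\cP_N\cP_M\subset\cP_{N+M}$, and a sum of at most $2^j$ elements of
$\cP_N$ lies in $\cP_{N+j}$. For $x\in F^m$, the set $\cP_N(x)$ of values at $x$
satisfies
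\begin{equation}\label{boxheight}
h_F(\cP_N(x))\le N\bigl(h_F(2)+h_F(x_1)+\dots+h_F(x_m)\bigr).
\end{equation}

By a \emph{prime} we mean a prime ideal $\fp$ of $\Z[T_1,\dots,T_m]$. Its
\emph{dimension} $\delta(\fp)$ is the Krull dimension of the quotient ring. Its
\emph{growth function} and its \emph{volume} are
$$g_\fp(N)=\log|\cP_N\bmod\fp|\quad\text{and}\quad
v(\fp)=\limsup_{N\to\infty}g_\fp(N)/N^{\delta(\fp)}.$$
Clearly $1\le g_\fp(N)\ll N^{m+1}$ for $N\ge1$. In particular, the zero ideal has
volume $O(1)$. For $x\in E^m$, we denote by $\fm_x$ the prime formed by the
polynomials vanishing at $x$, and we put $g_x(N)=g_{\fm_x}(N)=\log|\cP_N(x)|$.

Recall that $\delta(\fp)$ is the transcendence degree of the quotient ring over
the prime field, increased by $1$ in characteristic zero. Thus $\delta(\fm_x)=0$
if and only if $x$ generates a finite field, and $\delta(\fm_x)=1$ if and only if
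$x$ generates a global field. A strictly larger prime has strictly smaller
dimension. If $f\notin\fp$ and $\fq$ is a minimal prime over $\fp+(f)$, then
$\delta(\fq)=\delta(\fp)-1$, by the principal ideal theorem and the dimension
formula.

In dimension one, the volume controls heights. For one algebraic number, finer
relations between growth and height are given by Breuillard and
Varj\'u~\cite{BV}.

\begin{lemma}\label{volheight}
If $x\in E^m$ generates a global field $F$, then $h_F(y)\le v(\fm_x)$ for every
$y\in\{2,x_1,\dots,x_m\}$.
\end{lemma}

\begin{proof}
We may assume that $h_F(y)>0$. Put $t=2$ in characteristic zero, and let $t$ be a
transcendental coordinate of $x$ in characteristic $p$. Choose in $\Z[x]$ a basis
of $F$ over $\Q$, respectively $\F_p(t)$. Let $B$ be the set of its linear
combinations whose coefficients are integers in $[0,2^r)$, respectively elements
of $\F_p[t]$ of degree less than $r$. Then $\log|B|=rh_F(t)$ and
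$h_F(B-B)+h_F(2)\le rh_F(t)+C$, with $C$ independent of $r$.

Let $j$ be the least integer with $jh_F(y)>rh_F(t)+C$. By Lemma~\ref{root}, the
sums $\sum_{i<J}b_iy^{ji}$ with $b_i\in B$ are distinct. For fixed $r$, they lie
in $\cP_{jJ+o(J)}(x)$ as $J\to\infty$. Hence $v(\fm_x)\ge rh_F(t)/j$, and this
tends to $h_F(y)$ as $r\to\infty$.
\end{proof}

\section{Tools}

Our aim here is to find the order of magnitude of every growth function. We begin
with a discrete Brunn--Minkowski inequality, proved by compression as in Green
and Tao~\cite{GT}.

\begin{lemma}\label{BM}
Let $\Gamma\subset\Q^\delta$ be finite, let $j\Gamma$ be the sum of $j$ copies of
$\Gamma$, and let $Q=\{0,\dots,j-1\}^\delta$. Then
$|j\Gamma+Q|\ge j^\delta|\Gamma|$.
\end{lemma}

\begin{proof}
For a finite set $X$, define $X^*$ as follows. On each line parallel to the
$i$-th axis that meets $X$ in $s$ points, take the points whose $i$-th
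coordinates are $0,\dots,s-1$. Since $|U+V|\ge|U|+|V|-1$ for finite nonempty
$U,V\subset\Q$, we have $X^*+Y^*\subset(X+Y)^*$. Also $|X^*|=|X|$ and $Q^*=Q$.
Compressing for $i=1,\dots,\delta$ in turn, we reduce to the case
$\Gamma\subset\Z^\delta$. Then the subset $j\cdot\Gamma+Q$ of $j\Gamma+Q$ has
exactly $j^\delta|\Gamma|$ elements.
\end{proof}

The next lemma counts elements through a valuation of maximal rank. This device
is due to Okounkov~\cite{Okounkov}, and to Yuan~\cite{Yuan} in the arithmetic
setting. We need an estimate that is uniform in $\fp$.

\begin{lemma}\label{lower}
If $\fp$ is a prime of dimension $\delta$ and $M\ge N\ge1$, then
$$g_\fp(M)\gg(M/N)^\delta g_\fp(N).$$
In particular, $g_\fp(N)\ll v(\fp)N^\delta$.
\end{lemma}

\begin{proof}
We may assume that $\delta\ge1$. Let $L$ be the fraction field of the quotient
ring and let $S_N$ be the image of $\cP_N$ in $L$. Let $z_1,\dots,z_\delta\in S_1$
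be a transcendence basis chosen among the images of the $T_i$, followed by
$z_\delta=2$ in characteristic zero. Order $\Q^\delta$ lexicographically. There
is a valuation $\nu:L^\times\to\Q^\delta$ for which
$\nu(z_1),\dots,\nu(z_\delta)$ is the standard basis. Indeed, assign to a
polynomial in the transcendence basis its least exponent, followed in
characteristic zero by the $2$-adic order of the corresponding coefficient, and
extend this valuation to the finite extension $L$. Put $\nu(0)=\infty$.

Let $a_N(\gamma)$ be the logarithm of the number of classes of
$S_N\cap\{\nu\ge\gamma\}$ modulo the group $\{\nu>\gamma\}$. Thus
$a_N(\gamma)\ge1$ if $\gamma\in\nu(S_N\setminus\{0\})$, and $a_N(\gamma)=0$
otherwise. Put $\alpha(N)=\sum_\gamma a_N(\gamma)$. We claim that, for an integer
$C=C(m)$ and all $j\ge1$,
\begin{equation}\label{three}
g_\fp(N)\le\alpha(N+1),\qquad \alpha(N)\le g_\fp(CN),\qquad
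j^\delta\alpha(N)\le\alpha(j(N+\delta)).
\end{equation}

For the first inequality, partition $S_N$ modulo $\{\nu>\gamma\}$, letting
$\gamma$ increase through $\nu(S_{N+1}\setminus\{0\})$. Since
$S_N-S_N\subset S_{N+1}$, each class splits into at most $2^{a_{N+1}(\gamma)}$
classes at step $\gamma$, and the final classes are singletons.

For the second, let $J$ be the number of values of $\nu$ on $S_N\setminus\{0\}$.
For each value $\gamma$, fix representatives of the classes counted by
$a_N(\gamma)$. The sums formed with one representative for each $\gamma$ are
distinct, as one sees from the least $\gamma$ at which two choices differ. Hence
$$J\le\alpha(N)\le g_\fp(N+\lceil\log J\rceil)\ll(N+\log J)^{m+1}.$$
This forces $\log J\ll N$, and the inequality follows.

For the third, let $\theta>0$ and $\Gamma=\{\gamma:a_N(\gamma)\ge\theta\}$. Take
$\gamma_1,\dots,\gamma_j\in\Gamma$ and $e\in\{0,\dots,j-1\}^\delta$, and choose
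$s_i\in S_N$ with $\nu(s_i)=\gamma_i$. Multiplication by
$s_2\cdots s_jz_1^{e_1}\cdots z_\delta^{e_\delta}$ maps $S_N$ into
$S_{j(N+\delta)}$, and shows that
$$a_{j(N+\delta)}(\gamma_1+\dots+\gamma_j+e)\ge a_N(\gamma_1)\ge\theta.$$
By Lemma~\ref{BM}, we have $a_{j(N+\delta)}\ge\theta$ at no fewer than
$j^\delta|\Gamma|$ points. Integrating over $\theta$ completes the proof of
\eqref{three}.

Together, these inequalities give $j^\delta g_\fp(N)\le g_\fp(C'jN)$ with
$C'=C'(m)$. If $M\ge C'N$, take $j=\lfloor M/(C'N)\rfloor$. Otherwise use
$g_\fp(M)\ge g_\fp(N)$.
\end{proof}

The following is an elementary form of B\'ezout's inequality.

\begin{lemma}\label{bezout}
Let $\fp\subset\fq$ be primes with $\delta(\fq)=\delta(\fp)-1$. If
$\fq\setminus\fp$ contains an element $f$ of $\cP_r$, where $r\ge1$, then
$v(\fq)\ll r\,v(\fp)$.
\end{lemma}

\begin{proof}
Let $B\subset\cP_M$ be a set of representatives of $\cP_M$ modulo $\fq$, and put
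$J=\lfloor M/r\rfloor$. The sums $\sum_{i<J}b_if^i$ with $b_i\in B$ lie in
$\cP_{3M}$. If two of them agree modulo $\fp$, reduction modulo $\fq$ shows that
they have the same $b_0$. We may then cancel $f$ modulo $\fp$ and repeat. So these
sums are distinct modulo $\fp$, and $Jg_\fq(M)\le g_\fp(3M)$. Let $M\to\infty$.
\end{proof}

We now cut down to a given prime by equations of least possible size. Chardin and
Philippon~\cite{CP} and Walsh~\cite{Walsh} used such chains to estimate the
Hilbert functions of varieties over a field.

\begin{proposition}\label{growth}
For every prime $\fm$ and every $N\ge1$,
$$g_\fm(N)\asymp\inf_{\fp\subset\fm}v(\fp)N^{\delta(\fp)},$$
where $\fp$ runs over the primes contained in $\fm$, including $\fm$ itself. In
particular, $g_\fm(3N)\ll g_\fm(N)$.
\end{proposition}

\begin{proof}
If $\fp\subset\fm$, then $g_\fm\le g_\fp$, and Lemma~\ref{lower} gives the upper
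bound.

For the lower bound, suppose that we have a prime $\fp\subset\fm$ of dimension
$\delta$ and an integer $1\le r\le N$ such that
\begin{equation}\label{invariant}
v(\fp)r^\delta\ll g_\fm(r).
\end{equation}
This holds initially with $\fp=0$ and $r=1$. By Lemma~\ref{lower},
\begin{equation}\label{onward}
v(\fp)s^\delta\ll g_\fp(s)\quad\text{for every }s\ge r.
\end{equation}
If $g_\fp(N)=g_\fm(N)$, we are done. Otherwise let $s\in[r,N]$ be least with
$g_\fp(s)>g_\fm(s)$. Then $v(\fp)s^\delta\ll g_\fm(s)$. This is \eqref{invariant}
if $s=r$, and follows from \eqref{onward} at $s-1$ if $s>r$.

Two elements of $\cP_s$ agree modulo $\fm$ but not modulo $\fp$. Their difference
$f\in\cP_{s+1}$ lies in $\fm\setminus\fp$. Let $\fq\subset\fm$ be a minimal prime
over $\fp+(f)$. It has dimension $\delta-1$, and Lemma~\ref{bezout} gives
$$v(\fq)s^{\delta-1}\ll v(\fp)s^\delta\ll g_\fm(s).$$
So we may replace $(\fp,r)$ by $(\fq,s)$. This happens at most $m+1$ times, and
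hence the final constant depends only on $m$.
\end{proof}

Primes of dimension zero will be excluded by the next lemma. Its proof is the
ratio set argument of Glibichuk and Konyagin~\cite{GK}.

\begin{lemma}\label{fill}
If $x\in E^m$ generates the finite field $\F_q$, then
$$g_x(2N+3)\ge\min(2g_x(N),\log q)-1.$$
\end{lemma}

\begin{proof}
Put $B=\cP_N(x)$ and $R=\{a/b: a,b\in B-B,\ b\ne0\}$. Assume first that $R=\F_q$.
On average over $\xi\in R$, the equation $a+\xi b=a'+\xi b'$ has at most
$|B|^2+|B|^4/q$ solutions in $B$. By the Cauchy--Schwarz inequality,
$|B+\xi\cdot B|\ge\frac12\min(|B|^2,q)$ for some $\xi\in R$.

Assume now that $R\ne\F_q$. The permutations $y\mapsto y+1$ and $y\mapsto x_iy$,
for $x_i\ne0$, generate a group containing all translations of $\F_q$. So one of
them maps an element of $R$ to some $\xi\notin R$. Then $|B+\xi\cdot B|=|B|^2$.

In both cases $\xi=a/b$ with $a\in\cP_{N+2}(x)$ and $b\in\cP_{N+1}(x)$, and
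$b\cdot B+a\cdot B\subset\cP_{2N+3}(x)$.
\end{proof}

\section{The size of a sum of dilates}

In this section $x\in E^m$ is given, $x_0=1$, and $A$ is a finite subset of $E$
with $n=\log|A|\ge1$.

A \emph{family} $\bX=(X|U)$ is a pair of finitely valued random variables, with
$X$ taking its values in $E$. Its entropy $H(\bX)$ is the conditional Shannon
entropy $H(X|U)$. We put $\xi\bX=(\xi X|U)$. For $\bY=(Y|V)$, we put
$\bX+\bY=(X+Y|U,V)$, where $(X,U)$ and $(Y,V)$ are always taken to be independent
copies. Note that $H(\bX+\bY)\ge H(\bX)$. Define
$$\kappa(\bX)=\sum_{i=0}^m\bigl(H(\bX+x_i\bX)-H(\bX)\bigr).$$

The next lemma is an entropy version of the minimization argument of
Petridis~\cite{Petridis}. The role of submodularity is played by the fibring
inequality of Gowers, Green, Manners and Tao~\cite{GGMT}, whose short proof we
include.

\begin{lemma}\label{atom}
Let $k\ge1$, assume that $|A+x_i\cdot A|\le2^k|A|$ for $0\le i\le m$, and put
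$\eta=3(m+1)k/n$. For every $L\ge1$, there is a family $\bX$ with values in $A$
and $H(\bX)\ge n/2$, such that every sum $\bW$ of at most $L$ nonzero dilates of
$\bX$ satisfies
$$H(\bW+x_i\bW)\le(1+\eta)H(\bW)\quad\text{for }0\le i\le m.$$
\end{lemma}

\begin{proof}
Put $\Phi=\kappa-\eta H$. This function is invariant under nonzero dilations. Let
$\phi$ be its infimum over the families with values in $A$. We have
$\phi\ge-\eta n$, and the uniform distribution on $A$ gives $\phi\le-2\eta n/3$.
Choose $\bX$ with $\Phi(\bX)\le\phi+\eta n/(6L)$. Then $\Phi(\bX)\le-\eta n/2$,
and so $H(\bX)\ge n/2$.

Let $\bW=(W|V)$ be any family and let $\bY=(Y|U)=\xi\bX$ be independent of it,
with $\xi\ne0$. Put $S=W+Y$, $\bS=(S|U,V)$ and $\bZ=(Y|S,U,V)$. The chain rule
gives
$$H(\bW)+H(\bY)=H(\bS)+H(\bZ).$$
Let primes denote an independent copy of all these variables. With every entropy
conditioned on $U,V,U',V'$, we have
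\begin{align*}
H(W+x_iW')+H(Y+x_iY')&=H(S+x_iS')+H(Y+x_iY'\,|\,S+x_iS')\\
&\ge H(S+x_iS')+H(Y+x_iY'\,|\,S,S').
\end{align*}
Therefore $\Phi(\bS)+\Phi(\bZ)\le\Phi(\bW)+\Phi(\bY)$. The family $\xi^{-1}\bZ$
has values in $A$, so that $\Phi(\bZ)\ge\phi$. It follows that
$$\Phi(\bW+\xi\bX)\le\Phi(\bW)+\eta n/(6L).$$
By induction, a sum $\bW$ of at most $L$ nonzero dilates of $\bX$ has
$\Phi(\bW)\le0$. The result follows, since each term of $\kappa(\bW)$ is
nonnegative.
\end{proof}

We deduce that there are few polynomial values at $x$.

\begin{proposition}\label{fewvalues}
For $0<\eps\le1$, there is $c=c(m,\eps)>0$ with the following property. If
$k\ge1$ and $|A+x_i\cdot A|\le2^k|A|$ for $0\le i\le m$, then
$$g_x(N)\le(1+\eps)n\quad\text{whenever }1\le N\le cn/k.$$
\end{proposition}

\begin{proof}
We have $n\ge1/c$, so we may assume that $n$ is large. If $N\le\log n$, the bound
$g_x(N)\ll N^{m+1}$ suffices. Assume therefore that $n<2^N$. Let $C=C(m,\eps)$ be
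a large integer, and put $Q=2^{CN}$ and $J=(m+C)N$. Take $\bX=(X|U)$ and $\eta$
from Lemma~\ref{atom}, with $L=2^J$. If $c$ is small enough, then
$(1+\eta)^J\le1+\eps/4$.

Starting from $\bX$, apply the operation $\bY\mapsto\bY+x_i\bY$ exactly $N$ times
for each $i\ge1$ with $x_i\ne0$, and call the result $\bW$. Let $\Xi$ be the set
of nonzero values at $x$ of the monomials of degree at most $N$. Then
$|\Xi|\le2^{mN}$, and $\xi\bX$ is a summand of $\bW$ for every $\xi\in\Xi$. Let
$\bS_j$ be the sum of $j$ copies of $\bW$. We reach $\bS_Q$ by $CN$ further
operations with $i=0$. Hence
$$H(\bS_Q)\le(1+\eta)^Jn\le(1+\eps/4)n.$$
So there is $1\le j<Q$ with $H(\bS_{j+1})-H(\bS_j)\le4n/Q$. Write $\bS_j=(Z|V)$,
independent of $(X,U)$. For $\xi\in\Xi$, the mutual information satisfies
\begin{equation}\label{info}
I(X;Z+\xi X\,|\,U,V)=H(\bS_j+\xi\bX)-H(\bS_j)\le4n/Q.
\end{equation}

For $y\in E$, let $\rho(y)$ be the total variation distance between the laws of
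$Z$ and $Z+y$ given $V$, averaged over $V$. Then $\rho(-y)=\rho(y)$ and
$\rho(y+y')\le\rho(y)+\rho(y')$. By \eqref{info} and Pinsker's inequality, the
law of $Z+\xi X$ given $X,U,V$ is on average within distance $2\sqrt{n/Q}$ of its
law given $U,V$. Let $X'$ be a conditionally independent copy of $X$ given $U$.
By the triangle inequality,
$$\mathbb E\,\rho(\xi(X-X'))\le4\sqrt{n/Q}\quad\text{for every }\xi\in\Xi.$$
Fano's inequality gives $n/2\le H(X|X',U)\le1+n\,\mathbb P(X\ne X')$, so that
$\mathbb P(X\ne X')\ge1/4$. Thus there is $y\ne0$ with
$\sum_{\xi\in\Xi}\rho(\xi y)\le16\cdot2^{mN}\sqrt{n/Q}$. Each $b\in\cP_N(x)$ is a
sum of at most $2^N$ elements of $\pm\Xi$. Hence, for $C$ large enough,
$$\rho(by)\le16\cdot2^{(m+1)N}\sqrt{n/Q}\le\eps/4.$$

Let $B$ be uniform on $y\cdot\cP_N(x)$ and independent of $(Z,V)$. An optimal
coupling, for each value of $(B,V)$, gives a variable $Z'$ that has the same law
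as $Z$ given $V$ and satisfies $\mathbb P(Z'\ne Z+B)\le\eps/4$. By Fano's
inequality again,
$$g_x(N)=H(B|Z,V)\le H(Z'|V)+H(B|Z,Z')
\le\Bigl(1+\frac\eps4\Bigr)n+1+\frac\eps4\,g_x(N).$$
Since $n$ is large, this gives $g_x(N)\le(1+\eps)n$.
\end{proof}

We can now treat a bounded number of dilates. Put
$$\Psi_x(n)=\inf\bigl\{v(\fp)^{1/\delta(\fp)}\,n^{1-1/\delta(\fp)} :
\fp\subset\fm_x,\ \delta(\fp)\ge1\bigr\}.$$

\begin{theorem}\label{few}
Let $0<\eps\le1$, and let $x\in E^m\setminus\{0\}$ generate a field with
$q\le\infty$ elements.
\begin{itemize}
\item[(i)] Let $|A|\ge2$, $|A|^{1+\eps}<q$ and $K\ge2$. If
$|A+x_i\cdot A|\le K|A|$ for $1\le i\le m$, then $\log K\gg\Psi_x(\log|A|)$.
\item[(ii)] For every integer $2\le M<q$, there is $A\subset E$ with
$\log M\ll\log|A|\le\log M$ and
$$\log\frac{|A+x_1\cdot A+\dots+x_m\cdot A|}{|A|}\ll\Psi_x(\log|A|).$$
\end{itemize}
\end{theorem}

\begin{proof}
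(i) Put $k=2\log K$. By \eqref{calculus}, the hypothesis of
Proposition~\ref{fewvalues} holds. The prime $0$ gives $\Psi_x(n)\ll n$, so we may
assume that $n/k$ exceeds any given constant. Let $C=C(m)$ be a large integer and
put $N=\lfloor c(m,\eps/2)n/(Ck)\rfloor\ge1$. Then $g_x(CN)\le(1+\eps/2)n$. By
Proposition~\ref{growth}, there is a prime $\fp\subset\fm_x$, of dimension
$\delta$, with
$$v(\fp)N^\delta\ll g_x(N)\le2n.$$

Suppose that $\delta=0$. Then $\fp=\fm_x$, $q$ is finite, and
$g_x(N)\gg v(\fp)=\log q$, with a constant depending only on $m$. In particular
$g_x(N)\ge2$. Each application of Lemma~\ref{fill} doubles $g_x-1$, until $g_x$
reaches $\log q-1$. For a suitable $C$, we obtain
$g_x(CN)\ge\log q-1>(1+\eps)n-1$, a contradiction. So $\delta\ge1$, and
$v(\fp)(n/k)^\delta\ll n$ gives $\Psi_x(n)\ll k$.

(ii) Here put $n=\log M$, and let $N\ge1$ be least with $g_x(N)>n$. By
Proposition~\ref{growth}, $n\ll v(\fp)N^{\delta(\fp)}$ for all $\fp\subset\fm_x$.
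Hence $n/N\ll\Psi_x(n)$. If $N\le10(m+1)$, any set of size $M$ will do, since the
logarithm in (ii) is at most $mn$. Otherwise, as $g_x(N-1)\le n$, there is an
integer $j\in[N/3,N-1-m]$ with $g_x(j+m)-g_x(j)\ll n/N$. Take $A=\cP_j(x)$. The
sum of dilates lies in $\cP_{j+m}(x)$, and $n\ge\log|A|\gg g_x(3j)>n$. Thus
$\Psi_x(n)\ll\Psi_x(\log|A|)$, and (ii) follows.
\end{proof}

\section{Large sets of dilates}

Theorem~\ref{few} deals with boundedly many dilates at a time. We shall use the
size of $\Lambda$ to exclude primes of dimension at least $2$, and then assemble
the resulting global fields into one.

Until the end of the proof of Theorem~\ref{main}, we fix $0<\eps\le1$, $K\ge2$,
and finite sets $A,\Lambda\subset E$ that satisfy $2\le|\Lambda|\le|A|$,
\eqref{hyp} and \eqref{range}. We assume that some $\lambda_*\in\Lambda$ lies in
no subfield of size at most $|A|^{1+\eps}$. We may take $\lambda_*\ne0$. If
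$\Lambda$ generates an infinite field, we may also take $\lambda_*$ to generate
an infinite field. Put
$$m=\lceil40/\eps\rceil,\qquad n=\log|A|,\qquad k=\max(\log K,k_0),$$
$$\ell=\min(\log|\Lambda|,k),\qquad u=\lceil k^{1/m}\rceil,\qquad
N_0=\lceil ku^4/\ell\rceil.$$
The earlier results will be applied to tuples of length at most $13m+1$. Implied
constants now depend only on $\eps$. The constant $k_0$ is chosen afterwards, so
that $u$ is large compared with all of them.

Take $C\ge k_0^3$ in \eqref{range}. Then $n^2\ge n\log|\Lambda|\ge k^{2+\eps}$,
and therefore
\begin{equation}\label{room}
n\ell\ge k^{2+\eps/2}\ge k^2u^{15}.
\end{equation}

\begin{lemma}\label{base}
There is $\tau_0\in\Lambda^{m+1}$, having $\lambda_*$ as a coordinate, such that
$g_{\tau_0}(mu)\gg\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell\ge3\cdot2^m$. Put $e=\lfloor(\ell/3)^{1/m}\rfloor\le u$
and $B_0=\{0,1\}$. Let $1\le j\le m$ and suppose that $\log|B_{j-1}|=e^{j-1}$. The
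nonzero polynomials of degree less than $e$ with coefficients in
$B_{j-1}-B_{j-1}$ have altogether fewer than $e\,2^{2e^j}\le2^{3e^j}\le|\Lambda|$
roots. Choose $\lambda_j\in\Lambda$ outside these roots, and put
$B_j=\sum_{i<e}\lambda_j^i\cdot B_{j-1}$. Then $\log|B_j|=e^j$. Finally
$B_m\subset\cP_{me}(\lambda_1,\dots,\lambda_m)$ and $e^m\gg\ell$. Take
$\tau_0=(\lambda_1,\dots,\lambda_m,\lambda_*)$.
\end{proof}

\begin{lemma}\label{curve}
Let $x$ be a tuple of length at most $13m+1$, in any field, with
$g_x(mu)\gg\ell$. Let $\fp\subset\fm_x$ be a prime of dimension $\delta\ge1$, with
$v(\fp)N^\delta\ll ukN$ for some real $N\ge N_0$. Then $\delta=1$ and
$v(\fp)\ll uk$.
\end{lemma}

\begin{proof}
We have $N\ge u^4\ge mu$. If $\delta\ge2$, then Lemma~\ref{lower} gives
$$\ell\ll g_\fp(mu)\ll v(\fp)(mu)^\delta\ll(u/N)^2\,ukN\le\ell/u,$$
which is false for $u$ large.
\end{proof}

An \emph{expression of length $s$} is a formula built by additions and
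multiplications from $s$ occurrences of elements of $\Lambda\cup\{0,1\}$. By
\eqref{calculus} and induction, its value $\mu$ satisfies $K_1K_\mu\le K^{4s}$.
Let $\Lambda'$ be the set of values of the expressions of length at most $u$. We
call a tuple \emph{admissible} if it begins with $\tau_0$, has its entries in
$\Lambda'$, and has length at most $13m+1$.

Let $x$ be admissible and put $N=n/(uk)$. By \eqref{room}, $N\ge N_0$.
Theorem~\ref{few}(i), with $2^{4uk}$ in place of $K$, gives a prime
$\fp\subset\fm_x$ of dimension $\delta\ge1$ with $v(\fp)N^\delta\ll n=ukN$. By
Lemmas~\ref{curve} and~\ref{lower},
\begin{equation}\label{linear}
\delta(\fp)=1,\qquad v(\fp)\ll uk,\qquad g_x(s)\ll uks\ \text{ for all }s\ge1.
\end{equation}

The next step is to lift all of $\Lambda'$ consistently.

\begin{proposition}\label{lift}
There are a map $\mu\mapsto\tilde\mu$ from $\Lambda'$ to a field, a ring
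homomorphism $\Z[\tilde\mu:\mu\in\Lambda']\to E$ sending each $\tilde\mu$ to
$\mu$, and an admissible tuple $\tau$, with the following properties.
\begin{itemize}
\item[(a)] The tuple $\tilde\tau$ generates a global field $F_0$.
\item[(b)] If $\mu$ is the value of an expression of length at most $u$, then
$\tilde\mu$ is the value of the same expression with each $\lambda\in\Lambda$
replaced by $\tilde\lambda$.
\item[(c)] For all $\mu_1,\mu_2,\mu_3\in\Lambda'$, the field
$F'=F_0(\tilde\mu_1,\tilde\mu_2,\tilde\mu_3)$ is global, and
$h_{F'}(\tilde\mu_i)\ll uk$ for each $i$.
\end{itemize}
If $\Lambda$ generates an infinite field, we may take $\tilde\mu=\mu$.
\end{proposition}

\begin{proof}
Assume first that $\Lambda$ generates an infinite field. Then $\delta(\fm_x)\ge1$
for every admissible $x$, so that $\fp=\fm_x$ in \eqref{linear}. Take
$\tilde\mu=\mu$ and $\tau=\tau_0$, and apply Lemma~\ref{volheight}.

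Assume now that $\Lambda$ generates a finite field, which we embed in
$\overline{\F}_p$. Put $d=u^2$ and $N=dN_0$. For $0\le j\le4m$, let $G_j$ be the
maximum of $g_x(N)$ over the admissible tuples of length $m+1+3j$. By
\eqref{linear}, $G_j\ll k^2u^7$, so that $1\le G_j<u^{4m}$. Hence
$G_{j+1}\le uG_j$ for some $j<4m$. Let $\tau$ attain $G_j$.

In the rest of the proof, $x$ denotes any tuple $(\tau,\mu_1,\mu_2,\mu_3)$ with
$\mu_i\in\Lambda'$. By Proposition~\ref{growth},
$g_x(3N)\ll g_x(N)\le u\,g_\tau(N)$. Therefore
\begin{equation}\label{saturated}
g_x(3N)<d\,g_\tau(N).
\end{equation}
Let $\Omega\supset\Lambda'$ be the union of the sets $\cP_{N_0}(x)$. If
$\omega\in\cP_{N_0}(x)$, the sums $\sum_{i<d}b_i\omega^i$ with
$b_i\in\cP_N(\tau)$ lie in $\cP_{3N}(x)$. By \eqref{saturated}, two of them
coincide. So every $\omega\in\Omega$ is a root of a nonzero polynomial
$P_\omega$ of degree less than $d$ with coefficients in $\cP_{N+1}(\tau)$.

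Let $\fp\subset\fm_\tau$ be given by \eqref{linear}, and write its quotient ring
as $\Z[\hat\tau]$. The fraction field $F_0$ is global. By the extension theorem
for places, the homomorphism $\hat\tau\mapsto\tau$ extends to a homomorphism
$\pi:\cO\to\overline{\F}_p$, where $\cO$ is a valuation ring of $\overline{F_0}$
with maximal ideal $\ker\pi$. Let $h$ be the height on $\overline{F_0}$ given by
$h=h_{F'}/[F':F_0]$ on each finite extension $F'$. By Lemma~\ref{volheight}, $h$
is $O(uk)$ at $2$ and at the coordinates of $\hat\tau$.

Lift $P_\omega$ to a polynomial of degree less than $d$ with coefficients in
$\cP_{N+1}(\hat\tau)$. Its image under $\pi$ is nonzero, so it is a product of
linear polynomials over $\cO$ with nonzero images. One of these images vanishes
at $\omega$. The corresponding factor has a root $\tilde\omega\in\cO$ with
$\pi(\tilde\omega)=\omega$. By Lemma~\ref{root} and \eqref{boxheight},
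$h(\tilde\omega)\le C_1ukN$, with $C_1$ depending only on $\eps$. Call $y\in\cO$
\emph{small} if $[F_0(y):F_0]\le d$ and $h(y)\le C_1ukN$. We take $C_1$ large
enough for the coordinates of $\hat\tau$ to be small.

Let $y_1,y_2,y_3$ be small, and let $z$ be $y_1+y_2-y_3$ or $y_1y_2-y_3$. We claim
that $\pi(z)=0$ implies $z=0$. The field $F'=F_0(y_1,y_2,y_3)$ has degree at most
$d^3$ over $F_0$. By \eqref{room},
$$h_{F'}(z)\ll d^3ukN\ll u^{13}k^2/\ell\le n/u^2,$$
so that $h_{F'}(z)<n$. On the other hand, $\cO\cap F'$ is the ring of a finite
place whose residue field contains $\lambda_*$, and hence has more than $2^n$
elements. The claim follows from Liouville's inequality.

By the claim, $\tilde\omega$ is the only small element above $\omega$. In
particular $\tilde\tau=\hat\tau$, and $0,1,-1$ lift to $0,1,-1$. Moreover, the map
$\omega\mapsto\tilde\omega$ preserves all relations $\omega_1+\omega_2=\omega_3$
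and $\omega_1\omega_2=\omega_3$ in $\Omega$. This proves (a) and (b), and $\pi$
restricts to the required homomorphism.

Every $f\in\cP_{N_0}$ can be built from $0,\pm1$ and the variables by additions
and multiplications without leaving $\cP_{N_0}$. Hence $f(\tilde x)$ is the lift
of $f(x)$, and $g_{\tilde x}(s)=g_x(s)$ for $s\le N_0$. In particular,
$g_{\tilde x}(mu)\gg\ell$ and $g_{\tilde x}(N_0)\ll ukN_0$.
Proposition~\ref{growth} gives a prime $\fq\subset\fm_{\tilde x}$ with
$v(\fq)N_0^{\delta(\fq)}\ll ukN_0$. Since $\tilde x$ generates an infinite field,
$\delta(\fq)\ge\delta(\fm_{\tilde x})\ge1$. By Lemma~\ref{curve},
$\delta(\fq)=1$ and $v(\fq)\ll uk$. Thus $\fq=\fm_{\tilde x}$, and (c) follows
from Lemma~\ref{volheight}.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
For every $0<\eps\le1$, there is a constant $C$ with the following property. Let
$A$ and $\Lambda$ be finite subsets of a field $E$ with $2\le|\Lambda|\le|A|$, and
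let $K\ge2$. Assume that
\begin{itemize}
\item $|A+\lambda\cdot A|\le K|A|$ for every $\lambda\in\Lambda$;
\item $\log|A|\log|\Lambda|\ge C(\log K)^{2+\eps}$;
\item some element of $\Lambda$ lies in no subfield of size at most
$|A|^{1+\eps}$.
\end{itemize}
Then there are a global field $F$, generated by elements $\tilde\lambda$
$(\lambda\in\Lambda)$, and a ring homomorphism
$\Z[\tilde\lambda:\lambda\in\Lambda]\to E$ sending each $\tilde\lambda$ to
$\lambda$, such that
$$h_F(\tilde\lambda)\le C\log K\quad\text{for every }\lambda\in\Lambda.$$
If $F$ is a number field, then $[F:\Q]\le C\log K$. If $\Lambda$ generates an
infinite field, we may take $F$ to be this field and $\tilde\lambda=\lambda$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{lift}, and let $\tilde\Lambda'$ be the set of lifts of the
elements of $\Lambda'$. Let $F$ be the field generated by the $\tilde\lambda$ with
$\lambda\in\Lambda$. By (a) and (b), it contains $\tilde\Lambda'$ and $F_0$. By
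(c), it is finite over $F_0$, and hence global.

If $F$ has characteristic zero, put $t=1+1$. If $F$ has characteristic $p$, then
$F\ne F^p$, and we let $t$ be a generator $\tilde\lambda$ outside $F^p$. Such an
element is transcendental, and $F$ is separable over $\F_p(t)$. In both cases
$t\in\tilde\Lambda'$, and $F$ is separable over $F_1=F_0(t)$.

We claim that $F=F_1(\theta)$ for some $\theta\in\tilde\Lambda'$. Start with
$\theta=0$. Suppose that $\theta\in\tilde\Lambda'$ and that
$\tilde\lambda\notin F_1(\theta)$ for some $\lambda\in\Lambda$. Put
$F'=F_1(\theta,\tilde\lambda)$. By (c), we have $[F':F_1]\le h_{F'}(t)\ll uk$, so
that $[F':F_1]\le k^2$. Two distinct embeddings of $F'$ over $F_1$ agree on
$\theta+c\tilde\lambda$ for at most one $c\in F_1$. Hence
$F'=F_1(\theta+c\tilde\lambda)$ for all but at most $k^4$ values of $c$. Put
$s=\lceil4\log k\rceil+1$. The $2^s$ elements $\sum_{i<s}e_it^i$ with
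$e_i\in\{0,1\}$ are distinct, and by Horner's rule each has an expression of
length at most $3s$. We choose a suitable $c$ among them and replace $\theta$ by
$\theta+c\tilde\lambda$.

Each such step at least doubles $[F_1(\theta):F_1]$, keeps it at most $k^2$, and
adds at most $3s+1$ to the length of $\theta$. During the first $2\log k+1$ steps
this length is $O((\log k)^2)$, which is less than $u$. So $\theta$ stays in
$\tilde\Lambda'$ and the process stops within $2\log k$ steps. This proves the
claim.

Let $y$ be $2$ or one of the $\tilde\lambda$, and put $j=\lfloor u/2\rfloor$. By
(b), $y^j\in\tilde\Lambda'$. Since $F=F_0(t,\theta,y^j)$, property (c) gives
$$j\,h_F(y)=h_F(y^j)\ll uk.$$
Therefore $h_F(y)\ll k\le k_0\log K$. The bound on the degree is the case $y=2$.
\end{proof}

For a finite set $\Lambda$ of algebraic numbers, put $F=\Q(\Lambda)$ and
$$\mathfrak h(\Lambda)=\max\Bigl([F:\Q],\ \max_{\lambda\in\Lambda}h_F(\lambda)\Bigr).$$
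If $\Lambda\subset\CC$ contains a transcendental number, put
$\mathfrak h(\Lambda)=\infty$. Theorem~\ref{main} then reads as a lower bound.

\begin{corollary}\label{complex}
For $0<\eps<1/2$, there is $c>0$ such that all finite sets $A,\Lambda\subset\CC$
with $2\le|\Lambda|\le|A|$ satisfy
$$\max_{\lambda\in\Lambda}\ \log\frac{|A+\lambda\cdot A|}{|A|}
\ge c\min\Bigl(\mathfrak h(\Lambda),\ (\log|A|\log|\Lambda|)^{1/2-\eps}\Bigr).$$
\end{corollary}

\begin{proof}
For $\lambda\ne0$, we have $|A+\lambda\cdot A|\ge2|A|-1\ge\frac32|A|$. So
$K=\max_\lambda K_\lambda^2$ is at least $2$. Either \eqref{range} fails, or
Theorem~\ref{main} gives $\mathfrak h(\Lambda)\le C\log K$.
\end{proof}

Finally, the product structure of $A\times A$ is not essential. For
$(a,b)\in\CC^2$, write $\pi_\lambda(a,b)=a+\lambda b$ and $\pi_\infty(a,b)=b$.

\begin{corollary}\label{projections}
For $0<\eps\le1$, there is a constant $C$ with the following property. Let
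$P\subset\CC^2$ be finite, let $0,1\in\Lambda\subset\CC$ with
$|\Lambda|\le|P|^{1/3}$, and let $K\ge2$. If $|\pi_\lambda(P)|\le K|P|^{1/2}$ for
every $\lambda\in\Lambda\cup\{\infty\}$ and
$\log|P|\log|\Lambda|\ge C(\log K)^{2+\eps}$, then
$\mathfrak h(\Lambda)\le C\log K$.
\end{corollary}

\begin{proof}
Put $M=|P|^{1/2}$. Write $X\sim Y$ if $|X|,|Y|\ge K^{-O(1)}M$ and
$|X+Y|\le K^{O(1)}M$. By Lemma~\ref{PR}, $X\sim Y\sim Z$ implies $X\sim Z$, with a
larger absolute constant. Call $P'\subset P$ \emph{dense} if
$|P'|\ge K^{-O(1)}|P|$. For dense $P'$ and $\lambda\in\Lambda\setminus\{0\}$, the
Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TV} gives
$X\subset\pi_0(P')$ and $Y\subset\pi_\infty(P')$ with $X\sim\lambda\cdot Y$. In
particular $X\sim X$ and $Y\sim Y$.

Apply this to $P$ with $\lambda=1$, remove the points whose first coordinate is
in $X$, and repeat until half of $P$ has been removed. The sets $X$ are disjoint
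subsets of $\pi_0(P)$, so there are $K^{O(1)}$ rounds, and one round removes a
dense set. Inside this set, do the same with the second coordinate. We obtain a
dense $P'$ for which $A=\pi_0(P')$ and $B=\pi_\infty(P')$ satisfy $A\sim A$ and
$B\sim B$.

For each $\lambda\in\Lambda\setminus\{0\}$, one more application to $P'$ gives
$A\sim X\sim\lambda\cdot Y\sim\lambda\cdot B$. In particular $A\sim B$, and hence
$A\sim\lambda\cdot B\sim\lambda\cdot A$. So $|A+\lambda\cdot A|\le K^{O(1)}|A|$ for
every $\lambda\in\Lambda$. Since $\log|P|\ge\sqrt C\log K$, we have
$|A|\ge|P|^{1/3}$ for $C$ large, and Theorem~\ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} A. Balog and G. Shakan, On the sum of dilations of a set,
\emph{Acta Arith.} 164 (2014), 153--162.

\bibitem{Bloom} T. F. Bloom, A polynomial Freiman--Ruzsa inverse theorem for
function fields, arXiv:2501.11580.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, The
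sum-product conjecture is false for real numbers, arXiv:2605.28781.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, Entropy of Bernoulli convolutions
and uniform exponential growth of linear groups, \emph{J. Anal. Math.} 140
(2020), 443--481.

\bibitem{Bukh} B. Bukh, Sums of dilates, \emph{Combin. Probab. Comput.} 17
(2008), 627--639.

\bibitem{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation,
\emph{J. Algebraic Geom.} 8 (1999), 471--481.

\bibitem{CLtr} D. Conlon and J. Lim, Sums of transcendental dilates,
arXiv:2212.10128.

\bibitem{CLp} D. Conlon and J. Lim, Sums of dilates over groups of prime order,
arXiv:2409.17112.

\bibitem{CLalg} D. Conlon and J. Lim, Sums of algebraic dilates,
arXiv:2508.18586.

\bibitem{Currier} G. Currier, Sharp Szemer\'edi--Trotter constructions from
arbitrary number fields, arXiv:2304.04900.

\bibitem{Fiz} G. Fiz Pontiveros, Sums of dilates in $\Z_p$, arXiv:1203.2659.

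\bibitem{GK} A. A. Glibichuk and S. V. Konyagin, Additive properties of product
sets in fields of prime order, in \emph{Additive Combinatorics}, CRM Proc.
Lecture Notes 43, Amer. Math. Soc., 2007, 279--286.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of
Marton, \emph{Ann. of Math.} 201 (2025), 515--549.

\bibitem{GT} B. Green and T. Tao, Compressions, convex geometry and the
Freiman--Bilu theorem, \emph{Q. J. Math.} 57 (2006), 495--504.

\bibitem{GS} L. Guth and O. Silier, Sharp Szemer\'edi--Trotter constructions in
the plane, arXiv:2112.00306.

\bibitem{HR} Y. O. Hamidoune and J. Ru\'e, On dilates sums, arXiv:1005.4233.

\bibitem{KL} S. Konyagin and I. \L aba, Distance sets of well-distributed planar
sets for polygonal norms, \emph{Israel J. Math.} 152 (2006), 157--179.

\bibitem{KP} D. Krachun and F. Petrov, Tight lower bound on $|A+\lambda A|$ for
algebraic integer $\lambda$, arXiv:2311.09399.

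\bibitem{Lewko} M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields,
arXiv:2609.27023.

\bibitem{Okounkov} A. Okounkov, Brunn--Minkowski inequality for multiplicities,
\emph{Invent. Math.} 125 (1996), 405--411.

\bibitem{Petridis} G. Petridis, New proofs of Pl\"unnecke-type estimates for
product sets in groups, \emph{Combinatorica} 32 (2012), 721--733.

\bibitem{Plagne} A. Plagne, Sums of dilates in groups of prime order,
arXiv:1104.1997.

\bibitem{Ruzsa} I. Z. Ruzsa, An application of graph theory to additive number
theory, \emph{Scientia Ser. A} 3 (1989), 97--109.

\bibitem{Shakan} G. Shakan, Sum of many dilates, arXiv:1402.4721.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge
University Press, 2006.

\bibitem{Walsh} M. N. Walsh, The polynomial method over varieties,
\emph{Invent. Math.} 222 (2020), 469--512.

\bibitem{Yan} X.-H. Yan, Sums of several linear transformations,
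arXiv:2612.05519.

\bibitem{Yuan} X. Yuan, On volumes of arithmetic line bundles, arXiv:0811.0226.

\end{thebibliography}

\end{document}
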